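# Jacobi's derivative formula in every genus, and Igusa's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Igusa conjectured a generalization of Jacobi's derivative formula to every genus $g$, expressing a sum of Jacobian determinants of odd theta functions as a polynomial in theta constants. It was known for $g\le5$. We prove the formula for $g=6$. For $g\ge7$ we show that no nonzero linear combination of Jacobian determinants is a polynomial in theta constants, so the conjecture is false. We also prove a corrected formula in every genus. Its two sides are signed sums over all odd unimodular lattices of ranks $g$ and $g+2$.

## 1. Introduction

A *characteristic* is a pair $m=(m',m'')$ of columns in $\{0,1\}^g$, also viewed in $\mathbb F_2^{2g}$. Its parity is $q(m)=m'\cdot m''\in\mathbb F_2$, and we put $\langle a,b\rangle=q(a+b)+q(a)+q(b)$. The associated theta function is
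$$\theta_m(\tau,z)=\sum_{x\equiv m'\ (2)} i^{\,x\cdot m''}\exp\big(\pi i\,x^t\tau x/4+\pi i\,x\cdot z\big).$$
For a $g$-tuple $M$ of odd characteristics and a $(g+2)$-tuple $N$ of even ones, put
$$D(M)=\pi^{-g}\det\Big(\frac{\partial\theta_{m_j}}{\partial z_k}(\tau,0)\Big),\qquad P(N)=\prod_j\theta_{n_j}(\tau,0).$$
A tuple is *azygetic* if $\langle a+b,a+c\rangle=1$ for any three of its entries. If $(M,N)$ is azygetic, it is called a *special fundamental system*.

### Previous results

Jacobi's formula is $D(M)=-P(N)$ for $g=1$. It was extended to $g\le4$ by Rosenhain, Riemann, Weber and Frobenius, and to $g=5$ by Fay [F]; see [NR, §2.2]. Igusa [I2] determined the only polynomial in theta constants that a single $D(M)$ can equal, and Fay showed that this formula fails for $g=6$.

Igusa [I2, I3] proposed a formula for all $g$ with a sum of Jacobian determinants on the left and a sum of products of theta constants on the right. It is recorded as proved for $g\le5$ in [GS1, §1], and as conjectural for $g\ge6$ in [HPS, Remark 2.17]. We follow these accounts of the conjecture. Theorem 1 classifies all identities of this shape, so it does not depend on a choice of signs or index sets.

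### New results

Let $\bar O_n\subset GL_n(\mathbb F_2)$ be the group preserving the Hamming weight $\mathrm{wt}$ modulo 4. Since $\mathrm{wt}(x+y)\equiv \mathrm{wt}\,x+\mathrm{wt}\,y+2\,x\cdot y \pmod 4$, it preserves the dot product and fixes $(1,\dots,1)$. It contains $S_n$. It acts on $n$-tuples of characteristics, viewed as $2g\times n$ matrices, by right multiplication.

**Theorem 1.** *Let $\mathcal I_g$ be the space of linear combinations of the $D(M)$ that are polynomials in the theta constants $\theta_m(\tau,0)$.*

*(a) If $g\le6$, then for every special fundamental system $(M,N)$ there is an identity*
$$\sum_{\eta\in\bar O_g/S_g}\pm D(M\eta)=\sum_{\eta\in\bar O_{g+2}/S_{g+2}}\pm P(N\eta)\ne0,\tag{1}$$
*and these forms span $\mathcal I_g$. For $g=6$ the right side has 64 terms, and the left side is*
$$D(m_1,\dots,m_6)\pm D(m_1+s,\dots,m_6+s),\qquad s=m_1+\dots+m_6.$$

*(b) If $g\ge7$, then $\mathcal I_g=0$.*

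To state the corrected formula, let $R=\mathbb Z_{(2)}$ be the ring of rationals with odd denominator, and let $\chi$ be the nontrivial character modulo 4. Give the space $\mathbb Q^n$ of row vectors its standard inner product. Define
$$\mathcal L_n=\{\text{unimodular lattices }L\subset\mathbb Q^n:\ L\otimes R=R^n\},$$
$$G_n=\{\gamma\in O_n(R):\gamma\equiv1\bmod2\},\qquad \varepsilon(L)=\chi([\mathbb Z^n:\mathbb Z^n\cap L]).$$
Up to isometry, $\mathcal L_n$ consists of the positive definite odd unimodular lattices of rank $n$. Isometries between its members lie in $O_n(R)$, where $G_n$ has finite index. So $\mathcal L_n/G_n$ is finite. Write $G_L$ for the finite stabilizer of $L$ in $G_n$.

An $n$-tuple $C$ of characteristics gives $g\times n$ matrices $C',C''$. For $X\in M_{g\times n}(R)$ put
$$\varphi_C(X)=\begin{cases}i^{\operatorname{tr}(X(C'')^t)}&X\equiv C'\bmod2,\\0&\text{otherwise.}\end{cases}$$
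This depends only on $X$ modulo 4. With $\mathbf e(T)=\exp(\pi i\operatorname{tr}(T\tau)/4)$, define
$$D_L(M)=i^g\sum_X\varphi_M(X)\det X\ \mathbf e(XX^t),\qquad P_L(N)=\sum_X\varphi_N(X)\,\mathbf e(XX^t).$$
Here $L$ lies in $\mathcal L_g$ or $\mathcal L_{g+2}$ respectively, and $X$ runs over matrices with $g$ rows, all in $L$. For $L=\mathbb Z^n$ these series are $D(M)$ and $P(N)$.

**Theorem 2.** *For every $g\ge1$ and every special fundamental system $(M,N)$,*
$$\sum_{L\in\mathcal L_g/G_g}\frac{\varepsilon(L)}{|G_L|}D_L(M)=\pm4\sum_{L\in\mathcal L_{g+2}/G_{g+2}}\frac{\varepsilon(L)}{|G_L|}P_L(N)\ne0.\tag{2}$$

Formula (1) consists of the terms of (2) with $L\cong\mathbb Z^n$. The first other lattice is $E_8\oplus\mathbb Z$, which appears when $g=7$.

### Method

Grushevsky and Salvati Manni [GS2] obtain the Coble quartic by symmetrizing over cosets an expression built from Jacobian determinants. They identify the sum by multiplicity one, and show it is nonzero by one Fourier coefficient. The sums in (1) resemble this symmetrization, with orthogonal groups in place of the symplectic group. Summing over the finite groups $\bar O_n$ is not enough: one must sum over the whole genus of lattices.

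The interpretation of $D(M)$ and $P(N)$ as theta series of ranks $g$ and $g+2$ is Igusa's. The role of fundamental systems and the uniqueness in Theorem 1(a) also go back to him [I2, I3]; we prove what we need of these. Formula (2) is a Siegel–Weil formula twisted by a spinor character. Such formulas were found by Snitz [S] for $O(1)$ and $O(3)$, and Erez [E] gives criteria for theta lifts of characters to be isomorphic in higher rank. Our proof uses neither paper. Its main step is a signed count of $p$-adic lattices (Proposition 7).

## 2. Reductions and the prime 2

### The standard system

The *standard* special fundamental system is
$$m_j=(e_j,\ e_1+\dots+e_j),\qquad n_j=(e_j,\ e_1+\dots+e_{j-1})\qquad(1\le j\le g),$$
$$n_{g+1}=(0,\ e_1+\dots+e_g),\qquad n_{g+2}=0.$$
Thus $M'=I_g$ and $N'=(I_g|0)$.

The group $Sp(2g,\mathbb Z)$ acts on characteristics by affine maps $m\mapsto m^\sigma$ preserving $q$. It is transitive on special fundamental systems ([I1, Ch. V], [GS2, §2]). For the slash operator of weight $g/2+1$ we have
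$$D_L(M)|\sigma=\zeta\,D_L(M^\sigma),\qquad P_L(N)|\sigma=\zeta'P_L(N^\sigma),\tag{3}$$
with roots of unity $\zeta,\zeta'$ that are *independent of $L$*.

It suffices to check this on generators. The translation $\tau\mapsto\tau+B$ multiplies the coefficient function $\varphi(X)$ by $\exp(\pi i\operatorname{tr}(XX^tB)/4)$, which depends only on $X$ modulo 4. For $\tau\mapsto-\tau^{-1}$, apply Poisson summation with the pluriharmonic coefficient $1$ or $\det$ [M, II.7]. The lattice $L$ is self-dual and $L/4L=(\mathbb Z/4)^n$. So, up to a root of unity independent of $L$, the function $\varphi$ is replaced by
$$Y\mapsto2^{-gn}\sum_{X\bmod4}\varphi(X)\,i^{\operatorname{tr}XY^t}.$$
Neither operation involves $L$. Column by column, each sends $\varphi_m$ to a root of unity times $\varphi_{m^\sigma}$. This proves (3).

It is therefore enough to prove Theorem 2 for the standard system. Indeed, (3) then gives (2) for every system up to a root of unity. That root is $\pm1$, because both sides have rational Fourier coefficients.

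### Reflections

Let $s_v$ denote the reflection in $v$. For $n\ge g$ put
$$\Omega_n(T)=\{X\in M_{g\times n}(R):X\equiv(I_g|0)\bmod2,\ XX^t=T\}.$$
If this set is nonempty, then
$$T\equiv I\bmod2,\qquad T_{jj}\equiv1\bmod4.\tag{4}$$

**Lemma 3.**

*(a) The group $G_n$ is generated by the $s_v$ with $v\in R^n$ of odd norm, and is transitive on $\Omega_n(T)$.*

*(b) If $T$ satisfies (4) and $T=X_1X_1^t$ for a rational square matrix $X_1$, then $\Omega_g(T)\neq\emptyset$.*

*(c) Reduction modulo 2 maps $O_n(R)$ onto $\bar O_n$.*

*Proof.* (a) These reflections lie in $G_n$. Suppose two elements of $\Omega_n(T)$ have the same first $k-1$ rows. From their $k$-th rows subtract the common projection onto the span of the earlier rows. This projection lies in $2R^n$. We obtain vectors $x\equiv y\bmod 2$ of the same odd norm, orthogonal to the earlier rows.

The vectors $a=(x-y)/2$ and $b=(x+y)/2$ are orthogonal and have sum $x$, so one of them has odd norm. Accordingly $s_a$, or $s_b$ followed by $s_y$, sends $x$ to $y$ and fixes the earlier rows. By induction the reflections generate a transitive group. The case $g=n$, $T=I$ shows that this group is $G_n$.

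(b) Gram–Schmidt, by a matrix congruent to $I$ modulo 2, makes $T$ diagonal with entries $\equiv1\bmod4$. Since $\det T$ is a square, an even number of these entries are $5$ modulo 8. Units congruent to $1$ modulo 8 are squares in $\mathbb Z_2$, and $(1,2),(-2,1)$ are orthogonal of norm 5. Hence $T=X_2X_2^t$ with $X_2\equiv I\bmod2$ over $\mathbb Z_2$.

Write $X_1^{-1}X_2$ as a product of reflections over $\mathbb Q_2$, and approximate their vectors by rational ones. This gives a rational solution close to $X_2$, which lies in $\Omega_g(T)$.

(c) The image lies in $\bar O_n$ because $(x,x)\equiv\mathrm{wt}(x\bmod 2)\bmod4$. Conversely, lift an element of $\bar O_n$ to an integer matrix $Y$. By (b) there is $X\equiv I\bmod 2$ with $XX^t=YY^t$. Then $X^{-1}Y$ is an orthogonal lift. ∎

**Lemma 4.** *For a special fundamental system, the functions $\varepsilon(L)\varphi_N(X)$ and $\varepsilon(L)\varphi_M(X)\det X$ of the pair $(L,X)$ are invariant under $G_{g+2}$ and $G_g$ respectively.*

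*Proof.* Let $v\in R^n$ have odd norm, and let $k$ be its weight modulo 2, that is, its number of odd coordinates. Formula (5) below, applied at the primes $p\equiv3\bmod4$, gives
$$\varepsilon(Ls_v)=\chi((v,v))\,\varepsilon(L)=\chi(k)\,\varepsilon(L).$$
From $Xs_v=X-2Xv^tv/(v,v)$ we get $\varphi_C(Xs_v)=(-1)^{q(Cv^t)}\varphi_C(X)$.

Here $Cv^t$ is a sum of $k$ entries $c_j$ of $C$. Summing the azygetic condition over their triples counts each pair an odd number of times. So $q(Cv^t)=\sum q(c_j)+\binom k3$. The sign is therefore $\chi(k)$ for $C=N$ and $-\chi(k)$ for $C=M$. Now use $\det s_v=-1$ and Lemma 3(a). ∎

## 3. Counting lattices at an odd prime

Let $p$ be odd, and let $V$ be a nondegenerate quadratic space over $\mathbb Q_p$ containing a self-dual lattice. For self-dual $L,L'$, let $d(L,L')$ be the length of $L/(L\cap L')$.

We recall some standard facts. The group $O(V)$ is transitive on self-dual lattices, and their stabilizers have unit spinor norms [O, §§55, 92]. By the Cartan decomposition, $L'$ is obtained from $L$ by rescaling orthogonal hyperbolic pairs by $(p^{a_i},p^{-a_i})$, with $a_i\ge0$ and $\sum a_i=d(L,L')$. Hence $d(L,Lh)$ has the parity of the valuation of the spinor norm of $h$.

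A *sign function* is a function $\varepsilon_V(L)=\pm(-1)^{d(L,L_*)}$, for a fixed self-dual $L_*$ and a fixed sign. By the above,
$$\varepsilon_V(L)\varepsilon_V(L')=(-1)^{d(L,L')},\qquad \varepsilon_V(Ls_v)=(-1)^{\operatorname{ord}_p(v,v)}\varepsilon_V(L).\tag{5}$$

For a finitely generated $\mathbb Z_p$-submodule $A\subset V$, put $A^\vee=\{x\in V:(x,A)\subset\mathbb Z_p\}$. Call $A$ *integral* if $A\subset A^\vee$. When the sum is finite, put
$$S_V(A)=\sum_{L\supset A,\ L\text{ self-dual}}\varepsilon_V(L).$$

**Lemma 5.** *Put $\mu(Z)=(-1)^jp^{j(j-1)/2}$ for an $\mathbb F_p$-space $Z$ of dimension $j$. In a nondegenerate quadratic space over $\mathbb F_p$ of dimension $n$ and Witt index $r$,*
$$\sum_{Z\text{ totally isotropic}}\mu(Z)=(-1)^rp^{\lfloor(n-1)^2/4\rfloor}.$$

*Proof.* This is the Solomon–Tits Euler characteristic, and we include the argument. If $r=0$, then $n\le2$ and both sides equal 1. Otherwise fix an isotropic line $\ell$.

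Group the $Z\subset\ell^\perp$ by their image in $\ell^\perp/\ell$. An image of dimension $j$ comes from one $Z$ of dimension $j+1$ and from $p^j$ of dimension $j$. Their contributions cancel.

There are $p^{n-2}$ isotropic lines $\ell'\not\subset\ell^\perp$, and a $j$-dimensional $Z\not\subset\ell^\perp$ contains $p^{j-1}$ of them. The $Z$ containing a given $\ell'$ correspond to the totally isotropic subspaces of $(\ell+\ell')^\perp$. So the sum equals $-p^{n-2}$ times the sum for $\ell^\perp/\ell$. Induction finishes the proof. ∎

Let $c(V)$ be this number for the space $L/pL$. It does not depend on the self-dual lattice $L$.

**Lemma 6.** *If $A$ is integral and only finitely many self-dual lattices contain $pA$, then $S_V(pA)=c(V)S_V(A)$.*

*Proof.* Call self-dual lattices $L,L_0$ *adjacent* if $pL_0\subset L$. By duality this relation is symmetric. For adjacent lattices, the image $Z$ of $pL$ in $L_0/pL_0$ is totally isotropic of dimension $j=d(L,L_0)$. The intersection $L\cap L_0$ is the preimage $\Lambda_Z$ of $Z^\perp$.

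Given $L_0$ and $Z$, the possible $L$ correspond to the Lagrangians of the split $2j$-dimensional space $\Lambda_Z^\vee/\Lambda_Z$ that are transverse to $L_0/\Lambda_Z$. There are $p^{j(j-1)/2}$ of them. So their signs sum to $\varepsilon_V(L_0)\mu(Z)$.

For a self-dual $L\supset pA$, define
$$\rho(L)=A+(L\cap A^\vee).$$
Its dual is $A^\vee\cap(L+A)=\rho(L)$. Thus $\rho(L)$ is self-dual, contains $A$, and is adjacent to $L$.

Conversely, let $L_0\supset A$ and let $L$ be adjacent to $L_0$. Then $L\supset pA$. Since $L\cap L_0\subset L\cap A^\vee$, we have $\rho(L)=L_0$ exactly when $A+(L\cap L_0)=L_0$. This says that $Z\cap\bar A^\perp=0$, where $\bar A$ is the image of $A$ in $L_0/pL_0$. Möbius inversion on subspaces now gives
$$S_V(pA)=\sum_{L_0\supset A}\varepsilon_V(L_0)\sum_Z\mu(Z)\sum_{Y\subset Z\cap\bar A^\perp}\mu(Y).$$
The terms with $Y=0$ give $c(V)S_V(A)$.

Fix $j>0$. By Witt's theorem, $\mu(Y)\sum_{Z\supset Y}\mu(Z)$ has the same value for all $L_0$ and all totally isotropic $Y$ of dimension $j$. It remains to show that $\sum\varepsilon_V(L_0)=0$, where the sum is over the pairs $(L_0,Y)$ with such a $Y\subset\bar A^\perp$.

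Through $\Lambda=\Lambda_Y$, these pairs correspond to chains $A\subset\Lambda\subset L_0$ with $\Lambda^\vee/\Lambda\cong\mathbb F_p^{2j}$. For fixed $\Lambda$, the lattices $L_0$ correspond to all the Lagrangians of this split space. They form two families of equal size, and $\varepsilon_V$ takes opposite values on the two by (5). So the sum vanishes. ∎

**Proposition 7.** *Let $V=U\perp W$, where $U$ contains a self-dual lattice and $W$ is a plane with a self-dual lattice $W_0$. Let $A$ be a lattice of full rank in $U$, whose Gram determinant has valuation $2\ell$.*

*(a) Suppose $W$ is anisotropic, and normalize $\varepsilon_U(K)=\varepsilon_V(K\perp W_0)$. Then*
$$S_V(A)=(-p)^\ell S_U(A).$$

*(b) Suppose $W_0$ has a basis of isotropic vectors $f,f'$ with $(f,f')=1$. Define $k(L)$ by $L\cap\mathbb Q_pf=p^{k(L)}\mathbb Z_pf$. Then, counting self-dual lattices in $V$ and in $U$,*
$$\#\{L\supset A:k(L)=0\}=p^\ell\,\#\{K\supset A\}.$$

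*Proof.* We may assume that $A$ is integral, since otherwise both sides vanish.

(a) The sum is finite. Indeed, vectors of a self-dual $L\supset A$ have uniformly bounded $U$-components. Their $W$-components then have bounded norm, and so are bounded because $W$ is anisotropic.

We use induction on $g=\dim U$, and then on $\ell$. For $g=0$, the only self-dual lattice is $W_0$. For $g>0$, choose an orthogonal basis of $A$. Let $x$ be a basis vector whose norm has the least valuation $a$.

- If $a=0$, every self-dual lattice containing $A$ splits off $\mathbb Z_px$. Apply induction to $U\cap x^\perp$. This space contains a self-dual lattice by Witt's theorem, since a self-dual lattice of rank at least 2 represents every unit.
- If $a=1$, the reflection $s_x$ preserves $A$ and reverses both sign functions. Both sides vanish.
- If $a\ge2$, then $A=pA_1$ with $A_1$ integral, and the invariant $\ell$ of $A_1$ is smaller by $g$. By Lemma 6 it suffices to show $c(V)=(-p)^gc(U)$. The exponents of $p$ in Lemma 5 differ by $g$. Adding an anisotropic plane over $\mathbb F_p$ raises the Witt index by 1 if $g$ is odd, and by 0 or 2 if $g$ is even. This gives the sign.

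(b) If $k(L)=0$, then $L$ contains an isotropic vector pairing to 1 with $f$. Splitting off this hyperbolic plane gives
$$L=\mathbb Z_pf+\mathbb Z_p\big(f'+u-\tfrac12(u,u)f\big)+\{x-(x,u)f:x\in K\},$$
with $K\subset U$ self-dual and $u\in U$. This is a bijection between such $L$ and the pairs $(K,\ u\bmod K)$.

We have $A\subset L$ exactly when $A\subset K$ and $(u,A)\subset\mathbb Z_p$. For each $K\supset A$ there are $[A^\vee\cap U:K]=p^\ell$ choices of $u$. ∎

## 4. Proof of Theorem 2

Take the standard system. Let $a(T)$ and $b(T)$ be the coefficients of $\mathbf e(T)$ in the left and right sums of (2). We prove
$$a(T)=(-1)^g\,4\,b(T).$$

If $\Omega_{g+2}(T)$ is empty, then so is $\Omega_g(T)$, and both coefficients vanish. We may also assume that $T$ is integral.

Choose $X\in\Omega_{g+2}(T)$. Let $W$ be the rational plane orthogonal to its rows, and let $H\subset O(W)$ be the stabilizer of $X$ in $G_{g+2}$. Let $\mathcal L(X)$ be the set of lattices in $\mathcal L_{g+2}$ that contain the rows of $X$. Counting orbits of pairs $(L,X)$, Lemmas 3(a) and 4 give the finite sum
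$$b(T)=\varphi_N(X)\sum_{L\in\mathcal L(X)/H}\frac{\varepsilon(L)}{|H_L|}.\tag{6}$$

A member of $\mathcal L_n$ is the same as a family of self-dual lattices $L_p\subset\mathbb Q_p^n$, for $p$ odd, almost all equal to $\mathbb Z_p^n$. Moreover
$$\varepsilon(L)=\prod_{p\equiv3\,(4)}(-1)^{d(L_p,\mathbb Z_p^n)}.$$

### Case 1: $W$ is not isometric to $\mathbb Q^2$

By Witt cancellation $\Omega_g(T)$ is empty, so $a(T)=0$. We show that $b(T)=0$ by the codimension two argument from the theory of spinor genera (cf. [K]).

First, there are a prime $p\equiv3\bmod4$ and a vector $y\in W_p$ whose norm has odd valuation. Suppose not, and diagonalize $W$ with positive entries $\alpha,\beta$. Then $\alpha$ has even valuation at all such primes, so it is a sum of two rational squares. Also $W_p$ is anisotropic at all such primes, so $\alpha\beta$ is a square in each of these $\mathbb Q_p$. By Dirichlet's theorem $\alpha\beta$ is a rational square. Hence $W\cong\mathbb Q^2$, a contradiction.

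Replacing $H$ by $H^+=H\cap SO(W)$ multiplies the sum in (6) by $[H:H^+]$. Let $J$ be the restricted product of the groups $SO(W_{p'})$ over the odd primes $p'$. It is abelian, contains $H^+$, and acts on $\mathcal L(X)$. By (5), each element of $J$ multiplies $\varepsilon$ by a constant sign.

If some element of $J$ reverses $\varepsilon$, the sum vanishes, because that element commutes with $H^+$. Otherwise, the $J$-orbit of $L$ contributes
$$\varepsilon(L)\,\frac{[J:H^+J_L]}{|H^+\cap J_L|}.$$
Let $s_y$ act on $\mathcal L(X)$ at the prime $p$ only. It normalizes $J$, inverting the $p$-component. The stabilizer $J_L$ is a product of local stabilizers, so $J_{Ls_y}=J_L$. Thus $s_y$ permutes the $J$-orbits and, by (5), negates their contributions. Hence $b(T)=0$.

### Case 2: $W\cong\mathbb Q^2$

By Witt cancellation and Lemma 3(b), there is $X_0\in\Omega_g(T)$. We may take $X=(X_0|0)$, so that $W=\mathbb Q^2$ and $H=G_2$. Let $A$ be the lattice spanned by the rows of $X_0$, and put
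$$\delta=\det X_0,\qquad \Sigma=\sum_{K\in\mathcal L_g,\ K\supset A}\varepsilon(K).$$
Here $\delta$ is an odd integer, since $\delta^2=\det T$. Lemmas 3(a) and 4 give $a(T)=i^g\varphi_M(X_0)\,\delta\,\Sigma$.

For the standard system, $\varphi_M(X_0)=i^{\operatorname{tr}X_0}\varphi_N(X)$. We have $i^{1+x}=-\chi(x)$ for odd $x$, and $\delta$ is congruent modulo 4 to the product of the diagonal entries of $X_0$. Therefore
$$a(T)=(-1)^g\varphi_N(X)\,\chi(\delta)\,\delta\,\Sigma.\tag{7}$$

Identify $W$ with $\mathbb Q(i)$. For each prime $p=\pi_p\bar\pi_p\equiv1\bmod4$, put $z_p=\pi_p/\bar\pi_p$, which is congruent to 1 modulo 2. Let $F$ be the free abelian group generated by the $z_p$. Then $SO(W)=\langle i\rangle\times F$ and $H^+=\{\pm1\}\times F$. Since $H$ also contains complex conjugation, $[H:F]=4$.

At each $p\equiv1\bmod4$ we have the invariant $k(L_p)$ of Proposition 7(b). The element $z_p$ shifts $k(L_p)$ by $\pm1$ and preserves the invariants at the other primes. So $F$ acts freely on $\mathcal L(X)$, and the lattices with all $k(L_p)=0$ form a set of representatives.

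The sum of $\varepsilon$ over these representatives is a product of local sums. Apply Proposition 7(b) at $p\equiv1$ and Proposition 7(a) at $p\equiv3\bmod4$, with $\ell=\operatorname{ord}_p\delta$. We obtain
$$4\,b(T)=\varphi_N(X)\,\Sigma\prod_{p\text{ odd}}(\chi(p)p)^{\operatorname{ord}_p\delta}=\varphi_N(X)\,\chi(\delta)\,\delta\,\Sigma.$$
Comparison with (7) proves the identity. Finally, (7) gives $a(I_g)=\pm1$, so both sides are nonzero. ∎

## 5. Proof of Theorem 1

### The identity for $g\le6$

It is classical that every positive definite odd unimodular lattice of rank $n\le8$ is isometric to $\mathbb Z^n$. So for $g\le6$, every lattice in (2) has the form $L=\mathbb Z^n\gamma$ with $\gamma\in O_n(R)$, and $|G_L|=2^n$. By Lemma 3(c), the $G_n$-orbits correspond to the classes of $\eta=\gamma^t\bmod2$ in $\bar O_n/S_n$.

Write $C''\gamma^t=(C\eta)''+2B$. For integer matrices $Y$,
$$\varphi_C(Y\gamma)=(-1)^{\operatorname{tr}((C\eta)'B^t)}\varphi_{C\eta}(Y).$$
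Hence $P_L(N)=\pm P(N\eta)$ and $D_L(M)=\pm D(M\eta)$, with explicit signs. Multiplying (2) by $2^g$ gives (1).

We count the terms. For $2\le n\le8$, a row of an element of $\bar O_n$ has weight 1 or 5 and is not $(1,\dots,1)$. So $\bar O_n=S_n$ for $n\le5$. The $6\times6$ matrix with zeros on the diagonal and ones elsewhere lies in $\bar O_6$, and it sends $m_j$ to $m_j+s$. Thus for $n=6,7,8$ the orbit of the first basis vector has $n+\binom n5$ elements, and its stabilizer is $\bar O_{n-1}$. The indices $[\bar O_n:S_n]$ are therefore $2,8,64$.

### Decomposing an arbitrary identity

Now let $g$ be arbitrary. Modular forms of different weights are linearly independent. So every element of $\mathcal I_g$ is a linear combination of products $P(N)$ of exactly $g+2$ theta constants, with repetitions allowed.

For an $n$-tuple $C$, define a linear map $\lambda_C:\mathbb F_2^{2g}\oplus\mathbb F_2\to\mathbb F_2^n$ and a *label* $w_C:\mathbb F_2^{2g}\to\mathbb Z/4$ by
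$$\lambda_C(v,t)=(t+\langle c_j,v\rangle)_j,\qquad w_C(v)=\mathrm{wt}\,\lambda_C(v,q(v)).$$
Changing $t$ replaces a weight $k$ by $n-k$. So for fixed $n$ the label determines $\mathrm{wt}\,\lambda_C$ modulo 4 everywhere. By polarization it determines all dot products of values of $\lambda_C$. Also $w_{C\eta}=w_C$ for $\eta\in\bar O_n$.

The translation $\tau_{11}\mapsto\tau_{11}+2$ multiplies $D(C)$ or $P(C)$ by $i^{w_C(v_0)}$, where $v_0=(0,e_1)$. Conjugate this operator by $Sp(2g,\mathbb Z)$, using (3) and the identity $q(v)+\langle c,v\rangle=q(c)+q(c+v)$. For each $v\neq0$ we obtain an operator with eigenvalue $i^{w_C(v)}$. Joint eigenspaces are independent, so
$$\mathcal I_g=\bigoplus_w\mathcal I_{g,w},$$
where $\mathcal I_{g,w}$ consists of the forms
$$\Phi=\sum_{w_M=w}a_MD(M)=\sum_{w_N=w}b_NP(N).\tag{8}$$
These sums run over tuples up to order. The modular group permutes the spaces $\mathcal I_{g,w}$.

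**Lemma 8.** *If $w_M=w_N$, then $(M,N)$ is a special fundamental system.*

*Proof.* The hypothesis gives
$$\mathrm{wt}\,\lambda_N(v,t)-\mathrm{wt}\,\lambda_M(v,t)\equiv2(t+q(v))\pmod4.$$
Put $C=(M,N)$. Then $\lambda_C$ takes values of even weight, and polarization gives
$$\lambda_C(v,t)\cdot\lambda_C(v',t')=\langle v,v'\rangle.$$
Since $\lambda_C(0,1)\ne0$, the map $\lambda_C$ is injective. By dimension, its image is the whole even weight subspace of $\mathbb F_2^{2g+2}$.

If $\lambda_C(v,t)=e_i+e_j$, the last display forces $v=c_i+c_j$. Hence for distinct $i,j,k$,
$$\langle c_i+c_j,c_i+c_k\rangle=(e_i+e_j)\cdot(e_i+e_k)=1.\qquad∎$$

So if $\mathcal I_{g,w}\ne0$, we may use (3) to move any chosen pair $(M,N)$ in (8) to the standard system.

### Spanning for $g\le6$

With $(M,N)$ standard, compare the coefficients of $\mathbf e(I_g)$ in (8). A tuple $C$ can contribute only if, after reordering, $C'=I_g$ or $C'=(I_g|0)$.

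In that case $\lambda_C((0,e_j),0)$ is the $j$-th basis vector for $j\le g$. So the label determines the first $g$ coordinates of $\lambda_C$, and hence $c_1,\dots,c_g$. For a $(g+2)$-tuple it then determines the function
$$v\mapsto(-1)^{\langle c_{g+1},v\rangle}+(-1)^{\langle c_{g+2},v\rangle},$$
and hence the remaining unordered pair.

Thus only $M$ and $N$ contribute. Each contributes $\pm2^g$ by Lemma 4, so $|a_M|=|b_N|$. This holds for every pair in (8). If one coefficient vanishes, then all do, and therefore $\dim\mathcal I_{g,w}\le1$. For $g\le6$, the form (1) attached to $(M,N)$ is a nonzero element of this space. This proves (a).

### Vanishing for $g\ge7$

Call a nonsingular $X\in M_g(\mathbb Z)$ *rigid* if every $Y\in M_{g\times(g+2)}(\mathbb Z)$ with $YY^t=XX^t$ is obtained from $(X|0)$ by a signed permutation of columns. This property depends only on the row lattice of $X$. Clearly every $X\in GL_g(\mathbb Z)$ is rigid.

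**Lemma 9.** *For $g\ge7$, every basis matrix of the lattice*
$$A=\{x\in\mathbb Z^g:x_1+\dots+x_g\equiv0\bmod3\}$$
*is rigid.*

*Proof.* The lattice $A$ is generated by $3e_1$ and the roots $r_j=e_j-e_{j+1}$, $j<g$. Consider an isometric embedding of $A$ in $\mathbb Z^{g+2}$. We normalize it by signed permutations.

We may assume that it fixes $r_1$ and $r_2$. The image of $r_3$ is then $e_3-e_4$, after normalization, or $-e_1-e_2$. The second vector is congruent to $r_1$ modulo 2. This is impossible, since $(r_4,r_1)=0$ and $(r_4,r_3)=-1$.

For $j\ge4$, the image of $r_j$ has norm 2, and inductively its first $j-1$ coordinates are equal. They are therefore zero, and the image can be normalized to $r_j$.

The image of $3e_1$ now has the form
$$3e_1+c(e_1+\dots+e_g)+z,$$
where $c\in\mathbb Z$ and $z$ is supported on the last two coordinates. Its norm is 9, so
$$gc^2+6c+(z,z)=0.$$
For $g\ge7$ this forces $c=0$ and $z=0$. ∎

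Let $g\ge7$, and let $\Phi$ be as in (8), with the label of the standard system. Write
$$\Phi=\sum_{X\in M_g(\mathbb Z)}\alpha(X)\det X\ \mathbf e(XX^t)=\sum_{Y\in M_{g\times(g+2)}(\mathbb Z)}\beta(Y)\,\mathbf e(YY^t),$$
where $\alpha$ and $\beta$ depend only on residues modulo 4.

Every $g$-tuple $C$ with this label satisfies $\mathrm{wt}(u^tC')\equiv\mathrm{wt}(u)\bmod4$, as one sees by taking $v=(0,u)$. So $C'$ is invertible modulo 2, and $\alpha$ is supported on $GL_g(\mathbb Z/4)$. By averaging, we may also assume that $\alpha(X)\det X$ and $\beta(Y)$ are invariant under signed permutations of columns.

Let $X$ be rigid. The integer square matrices with Gram matrix $XX^t$ are then the signed column permutations of $X$. Comparing the coefficients of $\mathbf e(XX^t)$ gives
$$2^gg!\ \alpha(X)\det X=2^{g-1}(g+2)!\ \beta(X|0).\tag{9}$$

The map $GL_g(\mathbb Z)\to GL_g(\mathbb Z/4)$ is onto. So every class in $GL_g(\mathbb Z/4)$ contains both a matrix $X_1\in GL_g(\mathbb Z)$ and a basis matrix $X_3$ of $A$. Both are rigid, and they give the same values of $\alpha$ and $\beta$ in (9). But $\det X_1=\pm1$ and $\det X_3=\pm3$. Hence $\alpha$ vanishes on every class, and $\Phi=0$. This proves (b). ∎

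## References

- [E] R. Erez, *Morphisms of global theta lifts of non-trivial automorphic characters of orthogonal groups*, arXiv:2401.13469.
- [F] J. Fay, *On the Riemann–Jacobi formula*, Nachr. Akad. Wiss. Göttingen Math.-Phys. Kl. II (1979), 61–73.
- [GS1] S. Grushevsky, R. Salvati Manni, *Two generalizations of Jacobi's derivative formula*, arXiv:math/0310106.
- [GS2] S. Grushevsky, R. Salvati Manni, *On the Coble quartic*, arXiv preprint, December 2012.
- [HPS] J. Hanselman, A. Pieper, S. Schiavone, *Equations of genus 4 curves from their theta constants*, arXiv:2402.03160.
- [I1] J.-I. Igusa, *Theta Functions*, Springer, 1972.
- [I2] J.-I. Igusa, *On Jacobi's derivative formula and its generalizations*, Amer. J. Math. 102 (1980), 409–446.
- [I3] J.-I. Igusa, *Multiplicity one theorem and problems related to Jacobi's formula*, Amer. J. Math. 105 (1983), 157–187.
- [K] M. Kneser, *Darstellungsmaße indefiniter quadratischer Formen*, Math. Z. 77 (1961), 188–194.
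- [M] D. Mumford, *Tata Lectures on Theta I*, Birkhäuser, 1983.
- [NR] E. Nart, C. Ritzenthaler, *A new proof of a Thomae-like formula for non hyperelliptic genus 3 curves*, arXiv:1503.01012.
- [O] O. T. O'Meara, *Introduction to Quadratic Forms*, Springer, 1963.
- [S] K. Snitz, *Theta correspondence of automorphic characters*, arXiv:math/0509486.
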